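\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}

\def\w{\wedge}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\ft{\mathfrak{t}}
\def\cZ{\mathcal{Z}}
\def\cH{\mathcal{H}}
\def\cG{\mathcal{G}}
\def\Lm{\Lambda}
\def\lm{\lambda}
\def\om{\omega}
\def\ip{\mathbin{\lrcorner}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Spin(7) deformations of toric hyperk\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A toric hyperk\"ahler $8$-manifold of Taub--NUT type is a $\T^2$-fibration over $\C^3$ which degenerates along stacks of parallel special Lagrangian planes. We show that when the stacks are rotated independently, by arbitrary small elements of $SU(3)$, the new arrangement is realised at infinity by a complete torsion free $Spin(7)$-structure. The holonomy equals $Spin(7)$ unless four explicit angles agree in pairs. This realises an open set of the five-brane configurations for which Ohta and Townsend suggested $Spin(7)$ holonomy in 1997. As a special case we obtain a four-parameter family of homothety classes of complete metrics on $\R^8$ with holonomy $Spin(7)$.
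\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we construct complete metrics with holonomy $Spin(7)$ by deforming hyperk\"ahler ones. We start from one of the toric hyperk\"ahler eight-manifolds $M^8$ of Gauntlett, Gibbons, Papadopoulos and Townsend (GGPT) \cite{GGPT}, which we assume to be smooth and to have a torus fixed point. The orbit space $M^8/\T^2$ is $\C^3$, and the orbits degenerate along finitely many special Lagrangian planes. The hyperk\"ahler condition forces the direction of each plane to be determined by the circle that collapses along it, whereas the $Spin(7)$ condition only prescribes its phase. We prove that all of this extra freedom is realised near the hyperk\"ahler arrangement. Consequently \textit{every} such hyperk\"ahler metric is a uniform limit of complete metrics with holonomy equal to $Spin(7)$. Existence is Theorem \ref{main}, the holonomy criterion is Theorem \ref{holonomy}, and the examples are in Corollaries \ref{cor1} and \ref{cor2}.\\

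\textbf{Motivation.} The GGPT metrics are the M-theory duals of five-branes which meet at certain angles and preserve $3/16$ of the supersymmetry. The concluding section of \cite{GGPT} raises the possibility of similar solutions with less supersymmetry. Soon afterwards Ohta and Townsend \cite{OT} classified the supersymmetric pairs of five-branes, see also \cite{KOO}. They found a family described by four angles subject to one linear relation. It contains the GGPT configurations, but its generic member preserves only $1/16$ of the supersymmetry, and they suggested that these members are related to $8$-manifolds with holonomy $Spin(7)$. To our knowledge no such manifold has been constructed. The GGPT metrics come from superposing solutions of a linear equation, and this is no longer possible once the angles are changed.

The first complete metric with holonomy $Spin(7)$ is due to Bryant and Salamon \cite{BS}. On $\R^8$ the only example that we know of in the literature is the cohomogeneity one metric $\mathbb{A}_8$ of Cveti\v{c}, Gibbons, L\"u and Pope \cite{CGLP}, which has no parameter other than scale. Foscolo \cite{Foscolo} obtained infinitely many examples on circle bundles with short fibres over $G_2$ orbifolds. The work closest to ours is that of Cavalleri \cite{Cav}, who uses $\T^2$ bundles with small fibres over asymptotically conical Calabi--Yau $3$-folds, and who mentions fibrations with singular fibres as a harder problem. In our setting the singular fibres extend to infinity and the torus need not be small. Calabi--Yau metrics with comparable asymptotics have been found by Li \cite{Li} and Ma \cite{Ma} by means of the complex Monge--Amp\`ere equation, a tool that is unavailable here.

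Our result also contrasts with the compact case, where the holonomy of a metric with a parallel spinor is constant under Ricci-flat deformations \cite{AKWW}. In our families the holonomy jumps from $Sp(2)$, or from $Sp(1)\times Sp(1)$, to $Spin(7)$, even though the metrics vary continuously in every uniform $C^k$ norm.

We use Joyce's formulation of the nonlinear problem \cite[Chapters 10 and 13]{Joyce}. His estimates require an error that is small in $L^2$, while ours decays only like the inverse of the distance on a space with six-dimensional volume growth. We therefore work in $L^p$ with $p$ large. The main step is to solve the linearised equation on the flat orbit space and then lift the solution across the singular fibres, which becomes possible after a change of gauge along each plane.\\

\textbf{Outline of paper.} Section \ref{setup} describes the GGPT metrics and their geometry at infinity. In section \ref{linear} we prove that the linearised equation is unobstructed. In section \ref{rotating} we rotate the planes and solve the nonlinear equation. Section \ref{holsec} deals with the holonomy group and section \ref{examples} contains the examples.

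\section{Toric hyperk\"ahler $8$-manifolds as $Spin(7)$ manifolds}\label{setup}

\subsection{The basics}
We refer to \cite[Chapter 10]{Joyce} for the following facts. A $4$-form $\Phi$ on an $8$-manifold is \textit{admissible} if it is pointwise equivalent to the Cayley form. It then defines a $Spin(7)$-structure, a metric and an orientation. The structure is torsion free when $d\Phi=0$, and in that case the metric is Ricci-flat. There are splittings
\[\Lm^2=\Lm^2_7\oplus\Lm^2_{21},\qquad \Lm^4_+=\Lm^4_1\oplus\Lm^4_7\oplus\Lm^4_{27},\qquad \Lm^4_-=\Lm^4_{35},\]
and we write $\pi_{27}$, $\pi_{1+7}$ and so on for the projections. Here $\Lm^2_7=\{\beta:\beta\w\Phi=3*\beta\}$, and each of its non-zero elements is a multiple of the K\"ahler form of an orthogonal complex structure.

The tangent space at $\Phi$ to the admissible forms is $\Lm^4_1\oplus\Lm^4_7\oplus\Lm^4_{35}$. Hence for small $\xi$ the form $\Phi+\xi$ is admissible if and only if
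\begin{equation}\label{G}
\cG(\xi):=\pi_{27}\xi-Q(\xi-\pi_{27}\xi)=0,
\end{equation}
where $Q$ is a smooth $Spin(7)$-equivariant map into $\Lm^4_{27}$ vanishing to second order at $0$.

If $\Phi$ is torsion free and $v$ is a vector field then
\begin{equation}\label{gauge}
\pi_{27}\,d(v\ip\Phi)=0 .
\end{equation}
The spinor bundles are $S^-\cong TM$ and $S^+\cong\R\oplus\Lm^2_7\cong\Lm^4_1\oplus\Lm^4_7$. Up to a non-zero constant on each summand, $v\mapsto\pi_{1+7}\,d(v\ip\Phi)$ is the Dirac operator.

\subsection{The general setup}\label{general}
Let $\ft$ be a Euclidean plane with a lattice $\Gamma$, and put $\T^2=\ft/2\pi\Gamma$ and $B=\ft\otimes\R^3$. An orthonormal basis $e_1,e_2$ of $\ft$ gives coordinates $z=(x^1,x^2)\in\R^3\times\R^3$ on $B$. For $u=u^ie_i$ let $\mu_u(z)=u^1x^1+u^2x^2$.

By an \textit{arrangement} we mean vectors $u_1,\dots,u_m\in\Gamma$, $m\geq2$, any two of which form a basis of $\Gamma$, together with non-empty finite sets $S_a\subset\R^3$ such that no three of the planes
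\[H_{a,\lm}=\{\mu_{u_a}=\lm\},\qquad \lm\in S_a,\]
have a common point. The planes with a given $a$ form a \textit{stack} parallel to $P_a=\ker\mu_{u_a}$. Necessarily $m\leq 3$, but the stacks can be of any size. These are the conditions for the space below to be smooth and to have a fixed point.

An arrangement determines a complete hyperk\"ahler manifold $M^8$ with a triholomorphic $\T^2$ action, whose moment map $\pi:M\to B$ is the orbit map \cite{GGPT,Bie,BD}. The circle generated by $u_a$ fixes $\pi^{-1}(H_{a,\lm})$. Away from the planes $\pi$ is a principal bundle with a connection $\theta=\theta_1e_1+\theta_2e_2$, and
\begin{gather}
g=U_{ij}\,dx^i\cdot dx^j+U^{ij}\theta_i\theta_j,\qquad \om_k=\theta_i\w dx^i_k+U_{ij}\,dx^i_{k'}\w dx^j_{k''},\label{hk}\\
U=1+\sum_{a,\lm}\frac{u_a\otimes u_a}{2|\mu_{u_a}-\lm|},\qquad d\theta=-\sum_{a,\lm}u_a\,\mu_{u_a}^*\Big({*}d\frac1{2|\cdot-\lm|}\Big).\label{U}
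\end{gather}
Here $(U^{ij})=U^{-1}$ and $(k,k',k'')$ is a cyclic permutation of $(1,2,3)$. The volume form is $\det U\,dz\,\theta_1\theta_2$. Since the planes have codimension three, $\pi_1(M)$ is generated by loops in a free orbit. The circles of $u_1$ and $u_2$ both collapse, so $M$ is simply connected. The metric $g$ is induced by the torsion free $Spin(7)$-structure
\[\Phi=\tfrac12(\om_1^2+\om_2^2-\om_3^2).\]

Setting $U=1$ and $d\theta=0$ gives a constant Cayley form $\Phi_0$ on $W=\ft\oplus B$. As for any $\T^2$-invariant $Spin(7)$-structure, cf. \cite[Section 2]{Fowdar}, it can be expressed through an $SU(3)$-structure on the quotient:
\begin{equation}\label{flat}
\Phi_0=\theta_2\w\theta_1\w\om+\theta_1\w\mathrm{Re}\,\Omega+\theta_2\w\mathrm{Im}\,\Omega+\tfrac12\om^2 .
\end{equation}
Here $(\om,\Omega)$ is the standard structure on $B\cong\C^3$ in the coordinates
\begin{equation}\label{cx}
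(x^1_1+ix^2_1,\ \ x^1_2+ix^2_2,\ \ x^1_3-ix^2_3).
\end{equation}
Thus $SU(3)$, acting trivially on $\ft$, preserves $\Phi_0$. Each $P_a$ is special Lagrangian, with a phase that depends on $u_a$.

We identify invariant forms on the flat manifold $\T^2\times B$ with maps $\gamma:B\to\Lm^*W^*$, and denote their exterior derivative by $d_0$. We write $\hat\gamma$ for the form on the free part of $M$ which has the same coefficients in the coframe $(\theta,dz)$. Put
\[\la v\ra=(1+|v|^2)^{1/2},\qquad\rho=\la z\ra,\qquad r=1+\mathrm{dist}\Big(z,\bigcup_aP_a\Big).\]
Fix $R_0$ so that all the planes lie in $\{r\leq R_0-1\}$. Fix also a function $\kappa:B\to[0,1]$ with bounded derivatives, equal to $0$ for $r\leq R_0$ and to $1$ for $r\geq R_0+1$. On $\{r\geq R_0\}$ we have $\Phi=\hat\Phi_0+O(r^{-1})$ and $d\theta=O(r^{-2})$, with at least the same decay for all derivatives. For a \textit{constant} form $\xi$ let $E(\xi)=d(\kappa\hat\xi)$. Applying the linear map $E$ pointwise, we have for every $\gamma$
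\begin{equation}\label{E}
d(\kappa\hat\gamma)=\kappa\,\widehat{d_0\gamma}+E(\gamma),\qquad|E(\gamma)|\leq Cr^{-2}|\gamma|,
\end{equation}
and $E(\gamma)$ is supported in $\{r\geq R_0\}$.

\subsection{The geometry along a stack}\label{stack}
Choose smooth functions $\chi^0_a:B\setminus0\to[0,1]$ which are homogeneous of degree $0$, have disjoint supports, and satisfy $\chi_a^0=1$ near $P_a\setminus0$. Let $\chi_a$ be obtained by cutting off $\chi_a^0$ inside a large ball. On the support of $\chi_a$ the other stacks are then at distance at least $c\rho$. Note that $r\geq c\rho$ at all points where no $\chi_a$ equals $1$.

When working with the $a$-th stack we always take $e_1=u_a/|u_a|$ and write $x=x^1$, $y=x^2$. Then $P_a=\{x=0\}$, and $r$ is comparable to $\la x\ra$ on the support of $\chi_a$. We split $W$ into the Cayley planes
\[N_a=\mathrm{span}(e_1,\partial_{x_1},\partial_{x_2},\partial_{x_3}),\qquad L_a=\mathrm{span}(e_2,\partial_{y_1},\partial_{y_2},\partial_{y_3}).\]
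Their self-dual $2$-forms are spanned by $\om_k^N=\theta_1\w dx_k+dx_{k'}\w dx_{k''}$ and $\om_k^L=\theta_2\w dy_k+dy_{k'}\w dy_{k''}$ respectively. With $(\epsilon_k)=(1,1,-1)$,
\begin{equation}\label{split}
\Phi_0=\mathrm{vol}_{N_a}+\mathrm{vol}_{L_a}+\sum_k\epsilon_k\,\om^N_k\w\om^L_k .
\end{equation}

Let $X_a$ be the multi-Taub--NUT space with potential
\[V=1+\sum_{\lm\in S_a}V_\lm,\qquad V_\lm(x)=\frac{|u_a|^2}{2\,\big||u_a|x-\lm\big|}.\]
The $a$-th stack alone defines, by (\ref{hk}) and (\ref{U}), a manifold $Y_a=(X_a\times\R^3_y\times\R)/\Z$, where $\theta_2$ is the differential of the last coordinate. On the support of $\chi_a$ we have
\begin{equation}\label{near}
U=\mathrm{diag}(V,1)+O(\rho^{-1}),\qquad d\theta_1=-{*}dV+O(\rho^{-2}),\qquad d\theta_2=O(\rho^{-2}).
\end{equation}
The errors come from the other stacks. They are smooth on the base, and each derivative gains a factor $\rho^{-1}$.

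Over a ball in this region we can therefore identify $M$ with $Y_a$ so that the two connections differ by a smooth $1$-form on the ball, which we take in radial gauge. Over balls of any fixed radius the two hyperk\"ahler structures then differ by $O(\rho^{-1})$, with all derivatives. In particular $M$ has bounded geometry. It also follows that $\theta_2$ and the $2$-forms
\[\varpi_k=\theta_1\w dx_k+(V-1)\,dx_{k'}\w dx_{k''},\qquad\Theta_\lm=d\Big(\frac{V_\lm}V\theta_1\Big)+{*}dV_\lm\]
extend smoothly across the singular fibres over the support of $\chi_a$ and are bounded there, because this is true on $Y_a$. They satisfy
\begin{equation}\label{forms}
d\varpi_k=O(\rho^{-2}),\qquad d\Theta_\lm=0,\qquad|\Theta_\lm|\leq Cr^{-2}.
\end{equation}
On $X_a$ itself the forms $\Theta_\lm$ are anti-self-dual. They are a basis of the $L^2$ harmonic $2$-forms, and there are no $L^2$ harmonic forms in other degrees, see \cite{Ruback} and \cite[Section 7.1.2]{HHM}.

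From now on
\[p=10,\qquad q=\frac p{p-1},\qquad\delta=1-\frac6p .\]
Since $\det U\leq CV(x)$ on the support of $\chi_a$, for every $R\geq1$ and every function $h(y)$ we have
\begin{equation}\label{int}
\|\chi_ar^{-1}h\|_{L^p(r\geq R)}\leq CR^{-\delta}\|h\|_{L^p(\R^3)},\qquad\|\rho^{-1}\|_{L^p(r\geq R)}\leq CR^{-\delta}.
\end{equation}
The norms on the left are taken on $M$, and $R=1$ gives the whole manifold.

\section{The linearised problem}\label{linear}

All forms in this section and the next are $\T^2$-invariant. Let $\cZ$ be the Banach space of $L^p$ $4$-forms on $M$ which are closed as distributions. In view of (\ref{G}), we want to prescribe the $\Lm^4_{27}$ component of an element of $\cZ$.

We shall use the inequalities of Morrey and Hardy in the following form. If $n<p$ and $h$ is a function on $\R^n$ with $\nabla h\in L^p$ and $h(0)=0$, then
\begin{equation}\label{hardy}
|h(z)|\leq C|z|^{1-n/p}\|\nabla h\|_p,\qquad\big\||z|^{-1}h\big\|_p\leq C\|\nabla h\|_p .
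\end{equation}

We also need an operator on the plane $P_a=\R^3_y$. A form $w\in L^p(\R^3;\Lm^2_-L_a^*)$ can be written as $\theta_2\w h-*h$ for a $1$-form $h$ on $\R^3$. Let $h=h'+h''$ be the Helmholtz decomposition into closed and coclosed parts, and put
\[\cH w=\theta_2\w(h'-h'')+*(h'-h'').\]
Then $\cH$ is translation invariant and bounded on $L^p$. The form $\cH w$ is self-dual, and
\begin{equation}\label{H}
w+\cH w=2(\theta_2\w h'-*h'')\quad\text{is $d_0$-closed.}
\end{equation}

\subsection{Lifting solutions from the orbit space}
We first solve the equation up to an error concentrated near the planes.

\begin{Lemma}\label{lift}
For every $f\in L^p(B;\Lm^4_{27}W^*)$ there is $\eta\in\cZ$ such that, for all $R\geq R_0+1$,
\[\|\eta\|_p\leq C\|f\|_p,\qquad\|\pi_{27}\eta-\hat f\|_{L^p(r\geq R)}\leq CR^{-\delta}\|f\|_p .\]
\end{Lemma}

\begin{proof}
Assume $\|f\|_p=1$. Contraction with a non-zero vector is injective on self-dual $4$-forms, so the symbol of $\pi_{27}d_0$ on $3$-forms is surjective. By Mikhlin's multiplier theorem there is $\gamma':B\to\Lm^3W^*$ with
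\[\pi_{27}d_0\gamma'=f,\qquad\|\nabla\gamma'\|_p\leq C,\qquad\gamma'(0)=0.\]
This potential may grow like $\rho^\delta$, so the term $E(\gamma')$ in (\ref{E}) need not lie in $L^p$ near the planes. We remove its growing part in three steps.

\textit{Step 1: a change of gauge.} Fix $a$, and split $b=(e_1\ip\gamma')|_{L_a}$ into its self-dual and anti-self-dual parts $b^\pm$. Apply $\cH$, in the $y$ variables, to each first derivative of $b^-$. By Fubini's theorem the result is bounded in $L^p(B)$. By translation invariance it is the gradient of a map $\cH b^-:B\to\Lm^2_+L_a^*$, which we normalise to vanish at $0$. Approximating $\nabla b^-$ by gradients of test functions, we see from (\ref{H}) that $b^-+\cH b^-$ is $d_0$-closed on each slice $\{x=\mathrm{const}\}$.

By (\ref{split}) we have $(e_1\ip\partial_{x_k}\ip\Phi_0)|_{L_a}=-\epsilon_k\om_k^L$. Hence there is a unique $v_a:B\to\mathrm{span}(\partial_{x_k})$ such that $\gamma_a=\gamma'+v_a\ip\Phi_0$ satisfies
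\[(e_1\ip\gamma_a)|_{L_a}=b^-+\cH b^- .\]
Moreover $v_a(0)=0$ and $\|\nabla v_a\|_p\leq C$. Put $\gamma=\gamma'+\sum_a\chi_av_a\ip\Phi_0$. From (\ref{gauge}) and (\ref{hardy}),
\[\pi_{27}d_0\gamma=f,\qquad\|\nabla\gamma\|_p+\|\nabla\gamma_a\|_p\leq C,\qquad|\gamma|+|\gamma_a|\leq C\rho^\delta .\]

\textit{Step 2: the values along a stack.} Let $\bar\gamma_a(y)$ be the average of $\gamma_a(x,y)$ over $|x|\leq1$. Applying (\ref{hardy}) in the $x$ variables for the last estimate, we have
\begin{equation}\label{trace}
|\bar\gamma_a|\leq C\la y\ra^\delta,\qquad\|\nabla\bar\gamma_a\|_{L^p(\R^3)}\leq C,\qquad\|\la x\ra^{-1}(\gamma_a-\bar\gamma_a)\|_{L^p(B)}\leq C .
\end{equation}
Call a monomial in $\theta_1,\theta_2,dx_k,dy_k$ \textit{good} if it either omits $\theta_1$ or contains a factor $\theta_1\w dx_k$. Then $\bar\gamma_a=s_a+\theta_1\w\bar b_a$, where $s_a(y)$ is a combination of good monomials and $\bar b_a(y)\in\Lm^2L_a^*$. By Step 1 the form $\bar b_a$ is $d_0$-closed. Integrating along rays in $\R^3$ gives $c_a:\R^3\to L_a^*$ with
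\[d_0c_a=\bar b_a,\qquad|c_a|\leq C\la y\ra^{1+\delta}.\]

\textit{Step 3: the lift.} For a good monomial $\xi$ let $\tilde\xi=\hat\xi$ if $\xi$ omits $\theta_1$. Otherwise let $\tilde\xi$ be obtained from $\hat\xi$ by replacing one factor $\theta_1\w dx_k$ with $\varpi_k$. Put $\tau(\xi)=\tilde\xi-\kappa\hat\xi$ and extend $\tau$ linearly. Over the support of $\chi_a$ the form $\tau(\xi)$ is smooth, and (\ref{near}) and (\ref{forms}) give
\begin{gather*}
\tau(\xi)=O(r^{-1}),\qquad d\tau(\xi)=-E(\xi)+O(\rho^{-2}),\\
E(\theta_1\w\beta)=d(\kappa\theta_1)\w\hat\beta+O(\rho^{-2}|\beta|)\quad\text{for }\beta\in\Lm^2L_a^* .
\end{gather*}
Define the closed form
\[\eta=d\Big(\kappa\hat\gamma+\sum_a\chi_a\big(\tau(s_a)-d(\kappa\theta_1)\w\hat c_a\big)\Big),\]
where each summand is written in the basis adapted to its stack. We have $|d(\kappa\theta_1)|\leq Cr^{-2}$. On the support of $d\chi_a$ we have $r\geq c\rho$ and $|d\chi_a|\leq C\rho^{-1}$. Expanding the derivative therefore gives
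\[\eta-\kappa\,\widehat{d_0\gamma}=E\Big(\gamma-\sum_a\chi_a\bar\gamma_a\Big)+\sum_aO\Big(\chi_ar^{-1}\big(|\nabla\bar\gamma_a|+\la y\ra^{\delta-1}\big)\Big)+O(\rho^{\delta-2}).\]
The term containing $\la y\ra^{\delta-1}$ arises from $d\theta_2$ in $d\hat c_a$. Note that $\la y\ra^{\delta-1}\in L^p(\R^3)$ and $\rho^{\delta-2}\leq\rho^{-1}$.

The first term on the right is supported in $\{r\geq R_0\}$. It is at most $Cr^{-2}|\gamma_a-\bar\gamma_a|$ where $\chi_a=1$, and it is $O(\rho^{\delta-2})$ where no $\chi_a$ equals $1$. By (\ref{int}) and (\ref{trace}), the whole right hand side has $L^p$ norm at most $CR^{-\delta}$ on $\{r\geq R\}$, for every $R\geq1$. Finally, the projections $\pi_{27}$ defined by $\Phi$ and by $\hat\Phi_0$ differ by $O(r^{-1})$. Both estimates follow.
\end{proof}

\subsection{A Liouville theorem}
To control what happens near the planes we need to know the harmonic forms on the model space.

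\begin{Lemma}\label{liouville}
Let $\zeta$ be an invariant, closed, self-dual $4$-form on $Y_a$ such that $\int\la y\ra^{-4}|\zeta|^q<\infty$. Then $\zeta=\sum_\lm\Theta_\lm\w b_\lm(y)$ with $b_\lm(y)\in\Lm^2_-L_a^*$.
\end{Lemma}

\begin{proof}
The form $\zeta$ is harmonic. Expand it in a constant basis of $\Lm^*L_a^*$. Each coefficient $\zeta_I(y)$ is a form on $X_a$ satisfying $(\Delta_{X_a}+\Delta_y)\zeta_I=0$, where both Laplacians are non-negative. Interior estimates on unit balls, together with $\ell^q\subset\ell^2$, show that $\zeta_I$ is a smooth function of polynomial growth on $\R^3$ with values in each Sobolev space $W^{j,2}(X_a)$.

Let $\Pi$ be the spectral projection of $\Delta_{X_a}$ for a compact interval in $(0,\infty)$. The Fourier transform of the tempered distribution $\Pi\zeta_I$ is annihilated by $\Delta_{X_a}+|\xi|^2$. On the range of $\Pi$ this operator has a bounded inverse which is smooth in $\xi\in\R^3$, so $\Pi\zeta_I=0$. Hence each $\zeta_I(y)$ is an $L^2$ harmonic form on $X_a$, and $\zeta=\sum\Theta_\lm\w b_\lm$ with $b_\lm(y)\in\Lm^2L_a^*$. As $\zeta$ is self-dual and the $\Theta_\lm$ are anti-self-dual, the $b_\lm$ are anti-self-dual.
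\end{proof}

\subsection{Surjectivity}

\begin{Prop}\label{onto}
The map $\pi_{27}:\cZ\to L^p(\Lm^4_{27})$ is surjective.
\end{Prop}

\begin{proof}
For $\zeta\in L^q(\Lm^4_{27})$ let $\|\zeta\|_*$ be the norm of the functional $\eta\mapsto\int\la\zeta,\eta\ra$ on $\cZ$. By duality it suffices to prove $\|\zeta\|_q\leq C\|\zeta\|_*$. Suppose instead that
\[\|\zeta_n\|_q=1,\qquad\|\zeta_n\|_*\to0 .\]
We use a concentration-compactness argument, passing to subsequences freely.

By the Hahn--Banach theorem there are $4$-forms $\nu_n$ with $\|\nu_n\|_q\to0$ such that $\zeta_n-\nu_n$ annihilates $\cZ$. Averaging over $\T^2$ shows that it annihilates the differential of every compactly supported $3$-form. As $\zeta_n$ is self-dual,
\begin{equation}\label{almost}
d^*\zeta_n=d^*\nu_n,\qquad d\zeta_n=d{*}\nu_n .
\end{equation}
We shall use the following consequence of the interior estimate for $d+d^*$ and Rellich's lemma. If a sequence is bounded in $L^q_{loc}$ and its image under $d+d^*$ tends to $0$ in $W^{-1,q}_{loc}$, then it subconverges strongly in $L^q_{loc}$. This remains true for a smoothly convergent sequence of metrics.

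\textit{Step 1: compact sets.} By (\ref{almost}), $\zeta_n$ converges in $L^q_{loc}$ to a closed and coclosed form $\zeta\in L^q$, which annihilates $\cZ$. Since $M$ has bounded geometry, the harmonic form $\zeta$ is bounded and so lies in $L^p$. Thus $\zeta\in\cZ$, and pairing $\zeta$ with itself gives $\zeta=0$. Hence $\zeta_n\to0$ in $L^q_{loc}$. Because $\rho^{-1}$ tends to zero at infinity and lies in $L^p$, it follows that
\begin{equation}\label{weak}
\|\rho^{-1}\zeta_n\|_q+\|\rho^{-1}\zeta_n\|_1\to0 .
\end{equation}

\textit{Step 2: the harmonic modes of a stack.} Fix $a$ and $\lm\in S_a$. By (\ref{forms}) and (\ref{int}) there is $b_{n,\lm}\in L^q(\R^3;\Lm^2_-L_a^*)$ such that
\begin{equation}\label{mode}
\int_M\la\zeta_n,\chi_a\Theta_\lm\w\hat w\ra=\int_{\R^3}\la b_{n,\lm},w\ra\qquad\text{for all }w\in L^p(\R^3;\Lm^2_-L_a^*).
\end{equation}
We claim that $\|b_{n,\lm}\|_q\to0$. Let $\|w\|_p=1$. By (\ref{H}) we can write $w+\cH w=d_0c$, where $c:\R^3\to L_a^*$ has $\|\nabla c\|_p\leq C$ and $c(0)=0$. Then $|c|\leq C\rho$ by (\ref{hardy}), and so
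\[d(\chi_a\Theta_\lm\w\hat c)=\chi_a\Theta_\lm\w\big(\hat w+\widehat{\cH w}\big)+O(\rho^{-1}).\]
This is an element of $\cZ$ of bounded norm. On $Y_a$ the form $\Theta_\lm\w\cH w$ is anti-self-dual. By subsection \ref{stack}, its self-dual part on $M$ is therefore $O(\rho^{-1}r^{-2}|\cH w|)$. Pairing with $\zeta_n$ and taking the supremum over $w$, we obtain
\[\|b_{n,\lm}\|_q\leq C\big(\|\zeta_n\|_*+\|\rho^{-1}\zeta_n\|_q+\|\rho^{-1}\zeta_n\|_1\big),\]
which tends to zero by (\ref{weak}).

\textit{Step 3: tubes around the planes.} We show that $\|\zeta_n\|_{L^q(r\leq R)}\to0$ for each $R$. Fix $a$, divide $\R^3_y$ into unit cubes $I_j$, $j\in\Z^3$, and set
\begin{gather*}
A_n(j)=\int_{|x|\leq R,\ y\in I_j}|\zeta_n|^q,\qquad m_n(j)=\int_{y\in I_j}|\zeta_n|^q,\\
\ell_n(j)=\int_{y\in I_j}|\nu_n|^q+\sum_\lm\int_{I_j}|b_{n,\lm}|^q .
\end{gather*}
Then $t_n=n^{-1}+\sum_j\ell_n(j)$ tends to $0$, and the positive numbers
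\[G_n(j)=\sum_i\la i-j\ra^{-4}\big(m_n(i)+t_n^{-1}\ell_n(i)\big)\]
satisfy $\sum_jG_n(j)\leq C$. Suppose that $\sum_jA_n(j)$ stays bounded away from zero. By Step 1 so does the sum over $|j|\geq J_n$, for some $J_n\to\infty$. Hence there are $j_n$ with $|j_n|\to\infty$ and
\[G_n(j_n)\leq C'A_n(j_n).\]

Divide $\zeta_n$, $\nu_n$ and $b_{n,\lm}$ by $A_n(j_n)^{1/q}$, translate $j_n$ to the origin, and identify larger and larger regions of $M$ with regions of $Y_a$ as in subsection \ref{stack}. After this normalisation $\int\la y\ra^{-4}|\zeta_n|^q$ is bounded, while $\nu_n$ and $b_{n,\lm}$ tend to zero in $L^q_{loc}$. By (\ref{almost}) the forms $\zeta_n$ converge in $L^q_{loc}$ to a form $\zeta$ as in Lemma \ref{liouville}. The integral of $|\zeta|^q$ over $\{|x|\leq R,\ y\in I_0\}$ is $1$.

Now let $w$ be smooth and compactly supported in the translated variable. By H\"older's inequality and (\ref{int}), the region $r\geq R'$ contributes $O(R'^{-\delta})$ to the left side of (\ref{mode}), uniformly in $n$. We may thus pass to the limit and get $\int\la\zeta,\Theta_\lm\w w\ra=0$ for all $\lm$ and $w$. Lemma \ref{liouville} forces $\zeta=0$, a contradiction.

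\textit{Step 4: conclusion.} The form $f_n=|\zeta_n|^{q-2}\zeta_n$ has $\|f_n\|_p=1$. Write $f_n=\hat h_n$ on $\{r\geq R_0\}$ and extend $h_n$ by zero. Then $|h_n-\pi_{27}h_n|\leq Cr^{-1}|h_n|$. Let $\eta_n\in\cZ$ be given by Lemma \ref{lift} applied to $\pi_{27}h_n$. For $R\geq R_0+1$,
\[1=\int\la\zeta_n,\eta_n\ra+\int\la\zeta_n,f_n-\pi_{27}\eta_n\ra\leq C\big(\|\zeta_n\|_*+\|\zeta_n\|_{L^q(r\leq R)}+R^{-\delta}\big),\]
with $C$ independent of $n$ and $R$. Letting $n\to\infty$ and then $R\to\infty$ gives a contradiction.
\end{proof}

For the nonlinear problem we need one more derivative, and a gauge in which solutions are smooth. Let $\Delta=\nabla^*\nabla$ on $\Lm^4_1\oplus\Lm^4_7$. By Kato's inequality $e^{-t\Delta}$ is a contraction on $L^p$. By interior parabolic estimates $e^{-\Delta}$ maps $L^p$ continuously into every $W^{j,p}$. Define the Banach space
\[\mathcal X=\big\{(\eta,h)\in W^{1,p}(\Lm^4)\times L^p(\Lm^4_1\oplus\Lm^4_7)\ :\ d\eta=0,\ \ \pi_{1+7}\eta=e^{-\Delta}h\big\}.\]

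\begin{Cor}\label{onto2}
The map $\mathcal X\to W^{1,p}(\Lm^4_{27})$ given by $(\eta,h)\mapsto\pi_{27}\eta$ is surjective.
\end{Cor}

\begin{proof}
Given $f$, choose $\eta'\in\cZ$ with $\pi_{27}\eta'=f$ and put $h=\pi_{1+7}\eta'$. The section $w=\int_0^1e^{-t\Delta}h\,dt$ lies in $L^p$ and satisfies $\Delta w=h-e^{-\Delta}h$, so $w\in W^{2,p}$. By the Lichnerowicz formula $\Delta$ is the square of the Dirac operator. Hence $\Delta w=\pi_{1+7}\,d(v\ip\Phi)$ for a vector field $v\in W^{1,p}$.

The form $\eta=\eta'-d(v\ip\Phi)$ belongs to $\cZ$. It has $\pi_{1+7}\eta=e^{-\Delta}h$ and, by (\ref{gauge}), $\pi_{27}\eta=f$. Thus its self-dual part $\eta^+$ lies in $W^{1,p}$. The anti-self-dual part satisfies $d\eta^-=-d\eta^+\in L^p$, and therefore also $d^*\eta^-\in L^p$. Elliptic regularity gives $\eta^-\in W^{1,p}$.
\end{proof}

\section{Rotating the planes}\label{rotating}

\subsection{The approximate solution}
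Let $\sigma=(\sigma_1,\dots,\sigma_m)\in SU(3)^m$ be at a small distance $|\sigma|$ from the identity. The map
\[F_\sigma(z)=z+\sum_a\chi_a^0(z)(\sigma_az-z)\]
is a bi-Lipschitz homeomorphism of $B$ and a diffeomorphism of $B\setminus0$. It is homogeneous of degree one and equals $\sigma_a$ on a cone around $P_a$.

Consider the $d_0$-closed form $\psi^0=(\mathrm{id}\times F_\sigma)^*\Phi_0-\Phi_0$. Its coefficients are homogeneous of degree zero. Since each $\sigma_a$ preserves $\Phi_0$, it \textit{vanishes} on a cone around each $P_a$. Write $\psi^0=\psi^0_2+\psi^0_3+\psi^0_4$, where $\psi^0_j$ has degree $j$ in the differentials $dz$. Each summand is closed. If $\mathsf e$ is the Euler vector field of $B$, Cartan's formula gives
\[\psi^0=d_0\gamma^0,\qquad\gamma^0=\sum_j\frac1j\,\mathsf e\ip\psi_j^0 .\]
The form $\gamma^0$ is $O(|\sigma|\rho)$ and is supported where $r\geq c\rho$. We define closed $4$-forms on $M$ by
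\[\psi_\sigma=d(\kappa\hat\gamma^0),\qquad\Psi_\sigma=\Phi+\psi_\sigma .\]

By (\ref{E}), $\psi_\sigma$ and all its derivatives are $O(|\sigma|)$, and they depend continuously on $\sigma$ in the uniform norm. On the support of $\psi_\sigma$, outside a fixed compact set, $\Psi_\sigma$ differs by $O(\rho^{-1})$ in $C^1$ from the admissible form $\hat\Phi_0+\hat\psi^0$. Hence
\begin{equation}\label{error}
|\cG(\psi_\sigma)|+|\nabla\cG(\psi_\sigma)|\leq C\min(|\sigma|,\rho^{-1}).
\end{equation}

The meaning of $\Psi_\sigma$ is clearest in terms of the orbit map $\pi_\sigma=F_\sigma\circ\pi$. Outside a compact set, its singular fibres lie over the rotated planes $\sigma_aH_{a,\lm}$. Far from these planes $\Psi_\sigma$ is asymptotic to $\Phi_0$ in the coframe $(\theta,d\pi_\sigma)$. Along the $a$-th stack it is asymptotic to the model $Y_a$ rotated by $\sigma_a$.

\subsection{A general existence result}
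We can now correct $\Psi_\sigma$ without changing its behaviour at infinity.

\begin{Th}\label{main}
Let $(M^8,\Phi)$ be defined by any arrangement as in subsection \ref{general}. For all $\sigma$ in a neighbourhood of the identity in $SU(3)^m$ there is a smooth, $\T^2$-invariant, torsion free $Spin(7)$-structure $\Phi_\sigma$ on $M$, with the following properties.
\begin{enumerate}
\item $\Phi_{\mathrm{id}}=\Phi$, and $\sigma\mapsto\Phi_\sigma$ is continuous in every uniform $C^k$ norm.
\item $\Phi_\sigma-\Psi_\sigma$ tends to zero at infinity together with all its derivatives.
\item The induced metric $g_\sigma$ is complete, with bounded curvature and volume growth of order six.
\end{enumerate}
\end{Th}

\begin{proof}
We look for $(\eta,h)\in\mathcal X$ such that $\mathcal F_\sigma(\eta):=\cG(\psi_\sigma+\eta)$ vanishes. Write $\|\cdot\|$ for the $W^{1,p}$ norm, which controls the uniform norm because $p>8$. The map $Q$ is parallel and vanishes to second order. Hence, for small $\sigma$, $\eta$ and $\eta'$,
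\begin{equation}\label{quad}
\|\mathcal F_\sigma(\eta)-\mathcal F_\sigma(\eta')-\pi_{27}(\eta-\eta')\|\leq C\big(|\sigma|+\|\eta\|+\|\eta'\|\big)\|\eta-\eta'\| .
\end{equation}
By (\ref{error}), (\ref{int}) and dominated convergence, $\mathcal F_\sigma(\eta)\in W^{1,p}$ is continuous in $(\sigma,\eta)$. It vanishes at $(\mathrm{id},0)$.

The Bartle--Graves theorem \cite{BG} states that a bounded linear surjection of Banach spaces has a continuous, possibly nonlinear, right inverse $\mathcal R$ with $\|\mathcal Rf\|\leq C\|f\|$. Take such an $\mathcal R$ for the map of Corollary \ref{onto2}, and define
\[(\eta_0,h_0)=0,\qquad(\eta_{j+1},h_{j+1})=(\eta_j,h_j)-\mathcal R\,\mathcal F_\sigma(\eta_j).\]
For small $|\sigma|$, induction using (\ref{quad}) gives
\[\|\mathcal F_\sigma(\eta_j)\|\leq2^{-j}\|\mathcal F_\sigma(0)\|,\qquad\|(\eta_j,h_j)\|_{\mathcal X}\leq2C\|\mathcal F_\sigma(0)\|.\]
So the sequence converges, uniformly in $\sigma$, to a solution $(\eta,h)$ which is continuous in $\sigma$ and zero at the identity. The form $\Phi_\sigma=\Psi_\sigma+\eta$ is closed and admissible.

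It remains to prove regularity. The form $\xi'=\pi_{1+7}\psi_\sigma+e^{-\Delta}h$ is smooth with bounded derivatives. The small anti-self-dual form $\xi=\pi_{35}(\psi_\sigma+\eta)$ solves
\[d\big(\xi+Q(\xi+\xi')\big)=-d\xi' .\]
The symbol of $d$ is injective on $\Lm^4_-$, so this quasilinear system is overdetermined elliptic. As $\xi\in W^{1,p}_{loc}$ with $p>8$, difference quotients give $\xi\in W^{2,p}_{loc}$, and Schauder estimates then give smoothness. By bounded geometry, the resulting bounds on all derivatives are uniform on $M$ and in $\sigma$.

Since $\eta\in W^{1,p}$ tends to zero at infinity, (1) and (2) follow by interpolation. Finally $g_\sigma$ is uniformly equivalent to $g$, whose volume growth is of order six by (\ref{hk}) and (\ref{U}). This gives (3).
\end{proof}

\begin{Rem}\label{uniform}
The size of the neighbourhood is locally uniform in the inner product on $\ft$. Indeed, in a basis of $\Gamma$, changing the inner product only changes the constant term of $U$. It thus adds constant combinations of the bounded forms $dx^i_{k'}\w dx^j_{k''}$ to $\om_k$, on the same manifold $M$. The space $\cZ$ is unchanged and $\pi_{27}$ varies continuously in operator norm, so Proposition \ref{onto} holds with a locally uniform constant. The remaining constants depend only on the bounds in section \ref{setup}.
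\end{Rem}

\section{The holonomy group}\label{holsec}

Let $N,N'\subset W$ be $4$-planes with orthogonal projections $\Pi_N,\Pi_{N'}$. Their four \textit{principal angles} are the numbers in $[0,\pi/2]$ whose squared cosines are the eigenvalues of $\Pi_N\Pi_{N'}$ on $N$. If both planes are invariant under an orthogonal complex structure then these eigenvalues have even multiplicity, so the angles agree in pairs. We show that any reduction of the holonomy produces such a complex structure at infinity.

\begin{Th}\label{holonomy}
Suppose that, for some $a\neq b$, the principal angles between $\sigma_aN_a$ and $\sigma_bN_b$ do not agree in pairs. Then the holonomy group of $g_\sigma$ is equal to $Spin(7)$.
\end{Th}

\begin{proof}
If $\beta$ is a parallel tensor and $K$ is a generator of the torus action, then $\mathcal L_K\beta$ is parallel and is bounded by $C|\nabla K|$. By Theorem \ref{main}(2), $|\nabla K|\to0$ as $r\to\infty$. So every parallel tensor is $\T^2$-invariant. The torus has an isolated fixed point, over $H_{1,\lm}\cap H_{2,\lm'}$, and hence there is no non-zero parallel vector field.

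Suppose that the holonomy is not $Spin(7)$. As $M$ is simply connected and has no flat factor, the theorems of de Rham and Berger leave the groups $Sp(1)\times Sp(1)$, $Sp(2)$ and $SU(4)$. In each case there are at least two independent parallel spinors, all of the same chirality \cite{Wang}. Thus there is a parallel section $\beta$ of $\Lm^2_7$ of unit length.

\textit{The limit of $\beta$ at infinity.} Use $\pi_\sigma$ as the coordinate $z$ on the orbit space. By means of the coframe $(\theta,d\pi_\sigma)$, regard $\beta$ as a function with values in $\Lm^2W^*$. Put $\beta_R(z)=\beta(Rz)$. On compact subsets of the connected set $B^\circ=B\setminus\bigcup_a\sigma_aP_a$ we have, uniformly as $R\to\infty$,
\[d_0\beta_R\to0,\qquad\pi_{21}\beta_R\to0,\qquad|\beta_R|\to1,\]
where the projection and norm are those of $\Phi_0$. The first limit holds because $d\beta=0$ and $d\theta=O(r^{-2})$. The other two follow from Theorem \ref{main}(2).

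Hence $d_0\pi_7\beta_R\to0$ in $W^{-1,2}_{loc}$. The symbol of $d_0$ is injective on $\Lm^2_7$, so a subsequence of $\beta_R$ converges strongly in $L^2_{loc}$ to a $d_0$-closed map $\beta_\infty:B^\circ\to\Lm^2_7W^*$ of unit length. It is also coclosed, since $3*\beta_\infty=\beta_\infty\w\Phi_0$. A harmonic vector-valued function of constant length is constant, and so $\beta_\infty$ is a constant form.

\textit{The constraint from a stack.} Fix $a$. The invariant $1$-form $u_a\ip\beta$ is closed, so it equals $dh$ for an invariant function $h$ on $M$. It is bounded and vanishes along $\pi^{-1}(H_{a,\lm})$. We normalise $h$ to be zero on this connected set, for one $\lm$. Then $|h|\leq C(1+\mathrm{dist}(z,\sigma_aP_a))$ on a cone around $\sigma_aP_a$.

The functions $R^{-1}h(Rz)$ therefore subconverge on $B^\circ$ to an affine function which has differential $u_a\ip\beta_\infty$ and vanishes on $\sigma_aP_a$. It follows that $u_a\ip\beta_\infty$ annihilates both $\ft$ and $\sigma_aP_a$. Equivalently, $e_1\ip\sigma_a^*\beta_\infty=\sum_kc_k\,dx_k$ for some constants $c_k$.

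By (\ref{split}) the forms $\om^N_k+\epsilon_k\om^L_k$ lie in $\Lm^2_7$. Thus
\[\sigma_a^*\beta_\infty-\sum_kc_k(\om^N_k+\epsilon_k\om^L_k)\]
is an element of $\Lm^2_7$ with $e_1$ in its kernel, and so it is zero. We conclude that the complex structure defined by $\beta_\infty$ preserves $\sigma_aN_a$. This holds for every $a$, which contradicts the hypothesis.
\end{proof}

\section{Examples with holonomy $Spin(7)$}\label{examples}

\subsection{The four-angle configurations}\label{four}
Orient $\ft$ so that the angle $\phi$ from $u_1$ to $u_2$ lies in $(0,\pi)$. The space $B$ is a sum of three copies of $\ft$. Let $\sigma_2$ rotate them through the angles $s$, $t$ and $s+t$, and let the other $\sigma_a$ be the identity. By (\ref{cx}) we have $\sigma_2\in SU(3)$. We denote the resulting metric by $g_{s,t}$.

Each of $N_1$ and $\sigma_2N_2$ is a sum of four lines, one in each summand of $W=\ft^{\oplus4}$. The angles between corresponding lines are
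\begin{equation}\label{angles}
(\phi_1,\phi_2,\phi_3,\phi_4)=(\phi,\ \phi+s,\ \phi+t,\ \phi+s+t).
\end{equation}
This is the general solution of the relation $\phi_1+\phi_4=\phi_2+\phi_3$ found by Ohta and Townsend \cite[(14)]{OT}.

We have $\cos^2\phi_i=\cos^2\phi_j$ exactly when $\phi_i\equiv\pm\phi_j$ modulo $\pi$. Checking the three pairings shows that, for small $s$ and $t$, the principal angles agree in pairs only if $s=0$, $t=0$ or $2\phi+s+t=\pi$. These correspond to the three cases of enhanced supersymmetry in \cite[(15)]{OT}. Theorems \ref{main} and \ref{holonomy} now give:

\begin{Cor}\label{cor1}
For every arrangement and all sufficiently small $s,t$ with
\[st\,(2\phi+s+t-\pi)\neq0,\]
the complete metric $g_{s,t}$ has holonomy equal to $Spin(7)$. In particular, the hyperk\"ahler metric $g$ is a limit, in every uniform $C^k$ norm, of complete metrics with holonomy $Spin(7)$.
\end{Cor}

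For $m=2$ and $\phi=\pi/2$ the metric $g$ is the Riemannian product of two arbitrary multi-Taub--NUT spaces. In all other cases it has holonomy $Sp(2)$ \cite{GGPT}. Three single planes give $M=T^*\C P^2$. In general the Euler characteristic is the number of fixed points, $\sum_{a<b}|S_a||S_b|$, so infinitely many topological types occur.

\subsection{$Spin(7)$ metrics on $\R^8$}
Take $m=2$ and $S_1=S_2=\{0\}$. For $\phi=\pi/2$ we get the product of two Taub--NUT spaces. By Remark \ref{uniform} the manifold does not depend on $\phi$, so $M=\R^8$. We fix the scale by $|u_1|=1$. The same remark shows that Corollary \ref{cor1} applies on a non-empty open set of parameters $(|u_2|,\phi,s,t)\in\R^4$. Let us check that these parameters are geometric.

The map $\pi$ is $1$-Lipschitz for $g$, and $F_\sigma$ is an isometry on a cone around each plane. By Theorem \ref{main}(2), the differential of $\pi_\sigma$ thus has norm at most $1+o(1)$ at infinity. As $r\to\infty$ it approaches a Riemannian submersion. The fibres have bounded diameter, and each point of $M$ is within a bounded distance of any given set $\{r\geq R\}$. Since the planes have codimension three, after rescaling any segment in $B$ can be approximated by segments which avoid them. Hence $\pi_\sigma$ identifies the tangent cone at infinity of $g_{s,t}$ with the Euclidean space $B$.

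The curvature of $g_{s,t}$ tends to zero as $r\to\infty$. Along the $a$-th plane the upper limit of its norm is $\max|\mathrm{Rm}_{X_a}|=c_0|u_a|^{-2}$, where $c_0>0$ is universal. A homothety between two of our metrics therefore induces a linear similarity of $B$ which matches their pairs of planes $\{P_1,\sigma_2P_2\}$, and it preserves $|u_2|/|u_1|$ up to inversion. The angles between $P_1$ and $\sigma_2P_2$ are $\phi_2,\phi_3,\phi_4$, and by (\ref{angles}) they determine $(\phi,s,t)$ up to finitely many choices. We have proved:

\begin{Cor}\label{cor2}
There is a family of complete metrics on $\R^8$ with holonomy equal to $Spin(7)$, parametrised by a non-empty open subset of $\R^4$, in which each homothety class occurs only finitely many times. These metrics are $\T^2$-invariant and have bounded curvature, volume growth of order six and tangent cone $\R^6$ at infinity.
\end{Cor}

None of them is homothetic to $\mathbb{A}_8$, whose volume growth is of order seven.\\

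\noindent\textbf{Concluding Remarks.} Our method is perturbative. It allows every value of $\phi$ and every shape of torus, but only small $s$ and $t$, and we have not proved that all four-angle configurations are realised. A natural range to consider is the octahedron in which the four angles (\ref{angles}) lie in $(0,\pi)$. To reach all of it one would need a priori curvature bounds, which we do not have. We have also not determined the holonomy of $g_{s,t}$ on the three walls excluded in Corollary \ref{cor1}, where the count of supersymmetries in \cite{OT} suggests $SU(4)$ at a generic point.

\end{document}
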